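# From one quadrature to a secret key: Finite-size security of Gaussian-modulated quantum key distribution with homodyne detection

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper proves composable finite-size security against general attacks for the protocol of Grosshans and Grangier (2002), in which Alice sends Gaussian-modulated coherent states and Bob measures one randomly chosen quadrature of each. We compare an arbitrary attack with a regularized Gaussian reference state and deduct the resulting bias from the key length. The bound has a closed form. For $n$ pulses and security parameter $\varepsilon$, the key rate is within $O(\sqrt{\log(1/\varepsilon)/n})$ of the asymptotic rate under Gaussian collective attacks. The proof requires no symmetrization, additional measurement, or photon-number cutoff, and every pulse contributes to the key. A numerical illustration gives a positive rate at 10 dB of loss with $10^8$ pulses.

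## 1 Introduction

Continuous-variable quantum key distribution (QKD) produces secret keys with lasers and coherent receivers. Its basic coherent-state protocol, known as GG02, combines Gaussian modulation with homodyne detection of a random quadrature (Grosshans and Grangier, 2002). With reverse reconciliation (Grosshans et al., 2003), it has been operated over 80 km of fiber (Jouguet et al., 2013). An implementation needs a key length that is secure for a finite block of pulses, whatever joint operation the eavesdropper applies to them. This paper provides such a key length for GG02 and shows that it attains the Gaussian key rate in the limit.

The asymptotic theory is well established. Gaussian attacks are optimal among collective attacks (García-Patrón and Cerf, 2006; Navascués et al., 2006), and general attacks reduce asymptotically to collective ones once an energy test is added (Renner and Cirac, 2009). Finite-size rates for GG02, however, are usually computed under the assumption that the attack is both collective and Gaussian (Leverrier et al., 2010; Pirandola, 2021). Leverrier et al. (2013) give a finite-size reduction to collective attacks that includes a homodyne variant. It relies on rotational symmetrization and takes as input a finite-size bound for collective attacks whose constants were not known. Diamanti and Leverrier (2015) record composable finite-size security as open for this protocol.

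Complete proofs exist for neighboring protocols. Entropic uncertainty relations cover squeezed states, although they do not recover the Gaussian rate (Furrer et al., 2012). Discrete modulation is treated by Matsuura et al. (2021) and, for general constellations with heterodyne detection, by Kamin et al. (2026). The closest results concern Gaussian modulation with heterodyne detection. Leverrier (2015, 2017) proves security using the invariance of that measurement under passive linear optics, and Leverrier (2026) removes the need for active symmetrization. Homodyne detection with a random basis in each round lacks this invariance.

There is a second obstacle. The Gaussian bound on the eavesdropper's information involves the energy in both quadratures, but Bob observes only one of them. An arbitrarily large value in the other can go unnoticed, so his data cannot certify the energy of the block.

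We handle this difficulty by regularization. We first prove an operator inequality that bounds every guessing strategy in terms of a fixed Gaussian reference state. The inequality survives when a multiple of the identity is added to the reference state in each round. Averaging over a random size of this ridge term replaces the energy by a bounded function of it, at an explicit cost. We then show that homodyne data do certify this bounded function. Every inequality is valid for states entangled across rounds, so no reduction to collective attacks is needed.

To our knowledge, the result is the first explicit composable key length for GG02 against general attacks that leaves its optical part unchanged and converges to the Gaussian rate. At a fixed security parameter, the finite-size loss is $O(\sqrt n)$ bits, compared with $O(\sqrt{n\log n})$ in the heterodyne bound of Leverrier (2026). The acceptance test consists of two sums over the rounds. In our illustration, $10^9$ pulses retain about 96% of the asymptotic rate at 3 dB of loss and 72% at 10 dB.

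Section 2 describes the model and the protocol. Section 3 states the security theorem, the operator inequalities behind it, and the key rate. Section 4 evaluates the bound, and Section 5 discusses its scope. All proofs are in Appendix A.

## 2 Model and protocol

This section specifies the optical stage and the classical postprocessing, and then explains why the energy has to be regularized. Logarithms are natural unless indicated otherwise. Quadratures satisfy $[q,p]=2i$, so the vacuum variance is one.

### 2.1 Model

Fix $a>1$. For $i=1,\ldots,n$, Alice independently draws $X_i=(X_{i,q},X_{i,p})\sim\mathcal N(0,(a+1)I_2)$. She sends the coherent state with quadrature means $\sqrt{(a-1)/(a+1)}\,X_i$, so the modulation variance is $a-1$. Eve applies an arbitrary quantum channel to the $n$ pulses, forwards $n$ modes to Bob, and keeps a system $E$ with a separable Hilbert space.

Bob draws independent uniform bases $\Theta_i\in\{q,p\}$ and measures quadrature $\Theta_i$ of mode $i$, with outcome $Y_i$. He announces the bases after all measurements. We write $X_{i,\parallel}$ for the component of $X_i$ selected by $\Theta_i$ and $X_{i,\perp}$ for the other one.

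The protocol is tuned to a *reference channel*, a Gaussian channel with transmittance $\eta\in(0,1]$ and excess noise $\xi>0$. On this channel the rounds are independent and
$$
Y=\sqrt{\eta(a-1)/(a+1)}\,X_\parallel+\mathcal N(0,1+\eta\xi).
$$
The reference channel only determines the acceptance test and places no restriction on Eve. Let $b=1+\eta(a-1)+\eta\xi$ and $c=\sqrt{\eta(a^2-1)}$, and define
$$
\nu_{1,2}=\tfrac12\Big(\sqrt{(a+b)^2-4c^2}\pm(a-b)\Big),\qquad \nu_3=\sqrt{a(a-c^2/b)}.
$$
All three numbers exceed one. Put $N_k=(\nu_k-1)/2$, $\omega_k=\log(1+1/N_k)$, and $g_k=\omega_kN_k+\log(N_k+1)$. The mutual information of Alice and Bob and the Holevo information of Eve on the reference channel are
$$
I_G=\tfrac12\log\frac{b}{1+\eta\xi},\qquad \chi_G=g_1+g_2-g_3 .
$$
With reconciliation efficiency $\beta$, the asymptotic rate under Gaussian collective attacks is $\beta I_G-\chi_G$ (Devetak and Winter, 2005; Weedbrook et al., 2012).

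### 2.2 Postprocessing

A *key map* is a pair of measurable functions $z:\mathbb R\to\{0,\ldots,d-1\}$ and $w:\mathbb R\to\mathcal W$, with $\mathcal W$ finite. Bob keeps $Z_i=z(Y_i)$ as his raw key and publishes $W_i=w(Y_i)$.

**Example 1** (Quantile key map). Let $F_b$ be the distribution function of $\mathcal N(0,b)$ and let $Q$ be a positive integer. Define $Z$ and $W\in\{0,\ldots,Q-1\}$ by $\lfloor dQF_b(Y)\rfloor=QZ+W$. Thus $Z$ selects one of $d$ equally likely intervals, and $W$ locates $Y$ within it. Announcements of this kind are used for reconciliation by Origlia and Secondini (2024).

The test uses two scores $u$ and $v$, which are functions of $(X_\parallel,X_\perp,Y)$ defined in Section 3.1. Let $U$ and $V$ be their sums over the $n$ rounds. Thresholds $U_+,V_-$ and lengths $\ell_{\rm syn},\ell_{\rm tag},\ell$ are fixed in advance. As in Leverrier (2015), the test follows error correction.

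1. Bob announces $W^n$ and a function of $Z^n$ of length $\ell_{\rm syn}$ bits. Alice computes an estimate $\widehat Z^n$.
2. Bob announces a freshly drawn two-universal hash function with $\ell_{\rm tag}$ output bits, together with its value at $Z^n$.
3. Alice accepts if the hash of $\widehat Z^n$ agrees and if
$$
U\le U_+\quad\text{and}\quad V\ge V_- \tag{1}
$$
for every value of $Y^n$ compatible with $(\widehat Z^n,W^n)$. She announces her decision.
4. On acceptance, both parties apply a fresh public two-universal hash function to their raw keys and obtain $\ell$ bits each.

The extreme values needed in step 3 can be computed round by round.

Let $\varrho$ be the subnormalized state, on acceptance, of the two keys, the transcript, and $E$. Let $\varrho^{\rm id}$ be obtained from it by replacing the keys with two copies of an independent uniform string. The protocol is *$\varepsilon$-secure* if $\frac12\|\varrho-\varrho^{\rm id}\|_1\le\varepsilon$ for every attack. This is the usual composable criterion, and it includes both secrecy and correctness.

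### 2.3 Regularization of the energy

For a known state, Gaussian optimality bounds Eve's information through second moments. In a finite block, these moments cannot be bounded from homodyne data.

**Example 2** (An unobserved outlier). Eve simulates the reference channel and then displaces the $p$ quadrature of the first pulse by an arbitrarily large amount. With probability one half, Bob measures $q$ in that round, and all data have their honest distribution. A test that accepts honest runs therefore also accepts states of arbitrarily large energy with substantial probability.

A few such rounds can reveal only a few key symbols, so their contribution to the bound should be capped. A high cap is hard to certify by sampling, while a low cap distorts the Gaussian bound. The next section controls both effects with one parameter $t$, where the cap is $1/t$.

## 3 Theoretical results

We first define the scores and state the security theorem. We then give the three operator inequalities on which it rests and derive the key rate.

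*Notation.* A prime denotes transposition, $\|\cdot\|$ the Hilbert-space or operator norm, and $\|\cdot\|_1$ the trace norm. Inequalities between operators refer to the positive semidefinite order. A subscript $i$ on an operator indicates the round on which it acts, and identity factors are omitted.

### 3.1 Scores and key length

For $t>0$, let
$$
\tau_k=\tanh(t\omega_k/2),\qquad \lambda=e^{-t(\omega_1+\omega_2)},\qquad s=\frac{t\lambda}{1+\lambda},\qquad \rho=\frac{\nu_3}{a}<1 .
$$
Define $r$ by $\tanh 2r=2c/(a+b)$, and set $\zeta=(\cosh r,-\sinh r)'$ and
$$
D=\begin{pmatrix}X_\parallel\cosh r-Y\sinh r\\ Y\cosh r-X_\parallel\sinh r\end{pmatrix},\qquad
\Gamma_0=\operatorname{diag}(\tau_1^{-1}-1,\ \tau_2^{-1}-1),\qquad
\Gamma=\Gamma_0+I_2-\zeta\zeta' .
$$
The first score is
$$
u=u_*+\frac{D'\Gamma^{-1}D}{2s},\qquad
u_*=\frac1s\log\left(\frac{1+\lambda}{2}\sqrt{\frac{\det\Gamma}{\det\Gamma_0}}\right). \tag{2}
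$$
For the second score, let
$$
j_0=\log\frac{d(N_3+1)}{(N_1+1)(N_2+1)},\qquad
j_*=j_0+\frac1t\log\frac{\sqrt{(\rho-\tau_3)(\rho^{-1}-\tau_3)}}{1+\tau_3},
$$
and define
$$
j=j_*+\frac{\tau_3}{2t}\left[\frac{(X_\parallel-cY/b)^2}{\rho-\tau_3}+\frac{X_\perp^2}{\rho^{-1}-\tau_3}\right],\qquad
v=\frac1t\log\big(2-e^{-tj}\big). \tag{3}
$$
Thus $u$ is quadratic in the data, and $v$ is a bounded version of the quadratic score $j$.

**Assumption 1** (Balanced key map). If $Y\sim\mathcal N(0,b)$, then $z(Y)$ is uniform and independent of $w(Y)$.

**Assumption 2** (Admissible regularization). The matrix $\Gamma$ is positive definite, $\tau_3<\rho$, and $tj_*\ge-1/10$.

Both assumptions concern choices made by Alice and Bob. Assumption 1 holds in Example 1, and Leverrier (2026) uses the corresponding property of his reconciliation map. Assumption 2 holds for all sufficiently small $t$.

**Theorem 1.** *Suppose that Assumptions 1 and 2 hold. Let $\varepsilon\in(0,1)$ and*
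$$
H=V_--U_+-\frac{\pi^2}{6}nt-2\Big(\frac1s+\frac1t\Big)\log\frac1\varepsilon . \tag{4}
$$
*If*
$$
(\ell+\ell_{\rm syn}+\ell_{\rm tag})\log2\le H-2\log(1/\varepsilon), \tag{5}
$$
*then the protocol is $(4\varepsilon+2^{-\ell_{\rm tag}})$-secure against general attacks.*

*Proof.* See Appendix A.2.

The quantity $H$ bounds the min-entropy of the raw key after smoothing. In (4), the term $\pi^2nt/6$ is the allowance for regularization bias in the operator bound, and the last term accounts for sampling. The theorem holds for every $n$ and every pair of thresholds. It does not require the attack to have finite energy.

### 3.2 Operator inequalities and the bias bound

We use the entanglement-based description of the source (Weedbrook et al., 2012). Alice keeps one mode $A$ of a two-mode squeezed vacuum with variance $a$ and measures it by heterodyne detection, with outcome $(X_q,-X_p)$. After purification, an attack is a unit vector $\Phi$ on $A^nB^nE$. Our proof allows every such vector.

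Let $\sigma$ be the state of $AB$ on the reference channel. It is a centered Gaussian state in which $(q_A,q_B)$ and $(-p_A,p_B)$ both have variances $a,b$ and covariance $c$. Its normal modes are
$$
\begin{aligned}
q_1&=q_A\cosh r-q_B\sinh r,& p_1&=p_A\cosh r+p_B\sinh r,\\
q_2&=q_B\cosh r-q_A\sinh r,& p_2&=p_B\cosh r+p_A\sinh r .
\end{aligned}
$$
With $\hat n_k=(q_k^2+p_k^2-2)/4$, the energy operator $K=\omega_1\hat n_1+\omega_2\hat n_2\ge0$ satisfies
$$
e^{-K}=(N_1+1)(N_2+1)\,\sigma . \tag{6}
$$

For a basis $\theta$, let $(q_\parallel,q_\perp)$ equal $(q_A,p_A)$ if $\theta=q$ and $(-p_A,q_A)$ if $\theta=p$. Under $\sigma$, Bob's outcome has the $\mathcal N(0,b)$ density, denoted by $\gamma$. Given the outcome $y$, Alice's state $\sigma_{\theta,y}$ is Gaussian with means $(cy/b,0)$ and variances $(a-c^2/b,a)=(\rho\nu_3,\nu_3/\rho)$. It is therefore thermal, with mean occupation $N_3$, for the number operator
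$$
\hat n_{\theta,y}=\tfrac14\big[(q_\parallel-cy/b)^2/\rho+\rho q_\perp^2-2\big].
$$
Represent $B$ as $L^2(\mathbb R,dy)$ through the measured quadrature. Let $J_\theta$ be the operator on $AB$ that acts on $A$ as $j_0+\omega_3\hat n_{\theta,y}$ at each $y$. Then, at each $y$,
$$
e^{-J_\theta}=(N_1+1)(N_2+1)\,d^{-1}\sigma_{\theta,y}. \tag{7}
$$

Now fix a string of bases $\theta\in\{q,p\}^n$, and write $J_i$ for $J_{\theta_i}$ acting on round $i$. A *guessing strategy* assigns to each announcement $w^n$ a POVM $\{\Lambda^{w^n}_{z^n}\}_{z^n}$ on $E$. For $y\in\mathbb R^n$, let $\Lambda(y)=\Lambda^{w(y)}_{z(y)}$, with the key map applied to each coordinate. Let $T$ be the operator that acts on $E$ as $\Lambda(y)^{1/2}$ at each $y$. On a state vector $\varphi$, the strategy guesses $Z^n$ with probability $\|T\varphi\|^2$.

**Lemma 2** (Overlap with the reference state). *Under Assumption 1, for every $\theta$, every guessing strategy, and all $\mu_1,\ldots,\mu_n\ge0$,*
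$$
T\prod_{i=1}^n\big(e^{-K_i}+\mu_i\big)\,T\ \le\ \prod_{i=1}^n\big(e^{-J_i}+\mu_i\big).
$$

*Proof.* See Appendix A.1.

With all $\mu_i=0$, the lemma says that Eve guesses poorly when $\sum_iK_i$ is small and $\sum_iJ_i$ is large. It is a one-shot counterpart of linearizing an entropy at a reference state, as in Winick et al. (2018). The ridge term $\mu_i$ caps the contribution of round $i$ near $\log(1/\mu_i)$. Drawing these caps from an exponential distribution leads to the bounded operators
$$
\mathbf K=\sum_{i=1}^n\psi(K_i),\qquad \mathbf J_\theta=\sum_{i=1}^n\psi(J_i),\qquad\text{where}\quad \psi(k)=\frac{1-e^{-tk}}{t}.
$$

**Lemma 3** (Regularization bias). *Under Assumption 1, for every $\theta$ and every guessing strategy,*
$$
\big\|e^{\mathbf J_\theta/2}\,T\,e^{-\mathbf K/2}\big\|^2\le e^{\pi^2nt/6}.
$$

*Proof.* See Appendix A.1.

The function $\psi$ is useful because $e^{-tK}$ and $e^{-tJ_\theta}$ are Gaussian operators, which can be related to the data. For a bounded function $f$ of the data of one round, let $\mathsf M_\theta[f]$ be the operator on $AB$ whose expectation is the mean of $f$ when Bob uses basis $\theta$.

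**Lemma 4** (Certification by the scores). *Under Assumption 2,*
$$
\text{(i)}\quad \tfrac12\mathsf M_q[e^{-su}]+\tfrac12\mathsf M_p[e^{-su}]\le e^{-s\psi(K)},
\qquad
\text{(ii)}\quad \mathsf M_\theta[e^{tv}]\le e^{t\psi(J_\theta)}\ \text{ for }\theta\in\{q,p\}.
$$

*Proof.* See Appendix A.1.

Part (i) is the step that uses Bob's random choice of basis. As the energy grows, its right-hand side tends to a positive constant, in agreement with Example 2.

### 3.3 Key rate

It remains to choose thresholds that honest runs satisfy. On the reference channel, the means of $u-u_*$ and $j-j_*$ are
$$
m_u=\frac{\operatorname{tr}\big[\Gamma^{-1}(\operatorname{diag}(\nu_1,\nu_2)+\zeta\zeta')\big]}{2s},\qquad
m_j=\frac{\tau_3}{2t}\left[\frac{\rho\nu_3+1}{\rho-\tau_3}+\frac{a+1}{\rho^{-1}-\tau_3}\right].
$$
Let $\bar u=u_*+m_u$ and $\bar\jmath=j_*+m_j$. For $\kappa>0$, set
$$
\begin{aligned}
U_+&=n\bar u+2m_u\big(\sqrt{n\kappa}+\kappa\big)+1,\\
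V_-&=n\bar\jmath-\tfrac32nt\big(\bar\jmath^{\,2}+2m_j^2\big)-m_j\sqrt{10n\kappa}-1 .
\end{aligned} \tag{8}
$$

**Lemma 5** (Honest runs). *Under Assumption 2, on the reference channel, $U\le U_+-1$ and $V\ge V_-+1$ with probability at least $1-2e^{-\kappa}$.*

*Proof.* See Appendix A.3.

The margin of one absorbs the finite resolution of the announcement. As usual, define the reconciliation efficiency by $n\beta I_G=n\log d-\ell_{\rm syn}\log2$.

**Corollary 6.** *There are constants $C,t_0>0$, depending only on $(a,\eta,\xi,d)$, with the following property. Let $0<\varepsilon\le1/e$ and $\kappa=\log(1/\varepsilon)$, and suppose that $t=\sqrt{\kappa/n}\le t_0$. Use the thresholds (8), the key map of Example 1 with $Q=\lceil(n/\varepsilon)^C\rceil$, and $\ell_{\rm tag}=\lceil\log_2(1/\varepsilon)\rceil$. Then every key length with*
$$
\ell\log2\le n(\beta I_G-\chi_G)-C\sqrt{n\log(1/\varepsilon)}
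$$
*is $5\varepsilon$-secure against general attacks. On the reference channel, the protocol aborts with probability at most $3\varepsilon+P(\widehat Z^n\ne Z^n)$.*

*Proof.* See Appendix A.3.

By the Slepian–Wolf theorem, decoding can succeed with probability tending to one whenever $\beta I_G<I(X_\parallel;Z)$. This mutual information tends to $I_G$ as $d$ runs through the powers of two. Hence every rate below $I_G-\chi_G$ is attainable against general attacks.

## 4 Application

We evaluate the bound for two links with $a=5$, $\xi=0.02$, $d=16$, and an assumed efficiency $\beta=0.95$. We take $\varepsilon=2\times10^{-11}$ and $\ell_{\rm tag}=36$, so the protocol is $10^{-10}$-secure. The choice $\kappa=\log200$ limits the failure probability in Lemma 5 to 1%. We set $t=2/\sqrt n$ and do not optimize any of these parameters.

**Table 1:** Key rates against general attacks.

| | $\eta=0.5$ (3 dB) | $\eta=0.1$ (10 dB) |
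|---|---|---|
| $I_G$ | 0.5460 | 0.1680 |
| $\chi_G$ | 0.3491 | 0.1369 |
| $\bar u$ | $0.7303+18.0\,t$ | $0.8026+23.2\,t$ |
| $\bar\jmath$ | $3.1539+1.1\,t$ | $3.4383+0.3\,t$ |
| $m_u,\ m_j$ as $t\to0$ | 5.26, 1.71 | 4.92, 1.28 |
| $\ell/n$ | $0.2447-282/\sqrt n$ | $0.0326-289/\sqrt n$ |
| $\ell/n$ at $n=10^8$ | 0.216 | 0.003 |
| $\ell/n$ at $n=10^9$ | 0.235 | 0.023 |
| $\ell/n$ at $n=10^{10}$ | 0.241 | 0.029 |

*Notes:* The first five rows are in nats. Rates are in bits per pulse of an accepted block. They are obtained by expanding (4), (5), and (8) through order $n^{-1/2}$ and omit a remainder of order $1/n$. An implementation should evaluate those formulas directly.

The finite-size cost is almost the same on the two links. It matters more at 10 dB, or 50 km of standard fiber, because the asymptotic rate is smaller there. The bound on that link becomes positive slightly below $10^8$ pulses.

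## 5 Conclusion

Homodyne detection leaves one quadrature of each pulse unobserved, so the data cannot certify the second moments on which Gaussian optimality relies. This paper shows that a regularized energy can be certified and that it bounds Eve's guessing probability with a small, explicit bias. The result is a composable finite-size security proof for GG02 against general attacks, with a key rate that approaches the Gaussian rate at speed $n^{-1/2}$.

Several questions remain. We assume ideal Gaussian modulation and attribute any detector loss and noise to Eve, so the higher rates available with trusted detector noise are not covered. Our key maps act on one pulse at a time, and multidimensional reconciliation would require a block version of Lemma 2. Finally, we have not determined the best constant in the finite-size correction.

## References

Berta, M., Furrer, F., & Scholz, V. B. (2016). The smooth entropy formalism for von Neumann algebras. *Journal of Mathematical Physics, 57*, 015213.

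Devetak, I., & Winter, A. (2005). Distillation of secret key and entanglement from quantum states. *Proceedings of the Royal Society A, 461*, 207–235.

Diamanti, E., & Leverrier, A. (2015). Distributing secret keys with quantum continuous variables: Principle, security and implementations. *Entropy, 17*, 6072–6092.

Furrer, F., Franz, T., Berta, M., Leverrier, A., Scholz, V. B., Tomamichel, M., & Werner, R. F. (2012). Continuous variable quantum key distribution: Finite-key analysis of composable security against coherent attacks. *Physical Review Letters, 109*, 100502.

García-Patrón, R., & Cerf, N. J. (2006). Unconditional optimality of Gaussian attacks against continuous-variable quantum key distribution. *Physical Review Letters, 97*, 190503.

Grosshans, F., & Grangier, P. (2002). Continuous variable quantum cryptography using coherent states. *Physical Review Letters, 88*, 057902.

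Grosshans, F., Van Assche, G., Wenger, J., Brouri, R., Cerf, N. J., & Grangier, P. (2003). Quantum key distribution using Gaussian-modulated coherent states. *Nature, 421*, 238–241.

Jouguet, P., Kunz-Jacques, S., Leverrier, A., Grangier, P., & Diamanti, E. (2013). Experimental demonstration of long-distance continuous-variable quantum key distribution. *Nature Photonics, 7*, 378–381.

Kamin, L., George, I., Burniston, J., & Kanitschar, F. (2026). Unconditional security of discrete-modulated CV-QKD from infinite-dimensional MEAT. arXiv:2609.16105.

Laurent, B., & Massart, P. (2000). Adaptive estimation of a quadratic functional by model selection. *Annals of Statistics, 28*, 1302–1338.

Leverrier, A. (2015). Composable security proof for continuous-variable quantum key distribution with coherent states. *Physical Review Letters, 114*, 070501.

Leverrier, A. (2017). Security of continuous-variable quantum key distribution via a Gaussian de Finetti reduction. *Physical Review Letters, 118*, 200501.

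Leverrier, A. (2026). Finite-key security of Gaussian-modulated CVQKD without active symmetrisation. arXiv:2612.19372.

Leverrier, A., García-Patrón, R., Renner, R., & Cerf, N. J. (2013). Security of continuous-variable quantum key distribution against general attacks. *Physical Review Letters, 110*, 030502.

Leverrier, A., Grosshans, F., & Grangier, P. (2010). Finite-size analysis of a continuous-variable quantum key distribution. *Physical Review A, 81*, 062343.

Matsuura, T., Maeda, K., Sasaki, T., & Koashi, M. (2021). Finite-size security of continuous-variable quantum key distribution with digital signal processing. *Nature Communications, 12*, 252.

Navascués, M., Grosshans, F., & Acín, A. (2006). Optimality of Gaussian attacks in continuous-variable quantum cryptography. *Physical Review Letters, 97*, 190502.

Origlia, M., & Secondini, M. (2024). Soft reverse reconciliation for discrete modulations. arXiv:2411.04063.

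Pedersen, G. K. (1972). Some operator monotone functions. *Proceedings of the American Mathematical Society, 36*, 309–310.

Pirandola, S. (2021). Composable security for continuous variable quantum key distribution: Trust levels and practical key rates in wired and wireless networks. *Physical Review Research, 3*, 043014.

Renner, R., & Cirac, J. I. (2009). de Finetti representation theorem for infinite-dimensional quantum systems and applications to quantum cryptography. *Physical Review Letters, 102*, 110504.

Tomamichel, M., Schaffner, C., Smith, A., & Renner, R. (2011). Leftover hashing against quantum side information. *IEEE Transactions on Information Theory, 57*, 5524–5535.

Weedbrook, C., Pirandola, S., García-Patrón, R., Cerf, N. J., Ralph, T. C., Shapiro, J. H., & Lloyd, S. (2012). Gaussian quantum information. *Reviews of Modern Physics, 84*, 621–669.

Winick, A., Lütkenhaus, N., & Coles, P. J. (2018). Reliable numerical key rates for quantum key distribution. *Quantum, 2*, 77.

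## Appendix A Auxiliary results and proofs

*Additional notation and standard facts.* Let $|x\rangle$ be the coherent state with quadrature means $x\in\mathbb R^2$. For a bounded function $f$, let $\operatorname{Op}(f)=\int f(x)|x\rangle\langle x|\,dx/(4\pi)$, and similarly for several modes. This is the operator associated with $f$ under heterodyne detection. The map $\operatorname{Op}$ preserves order and sends $1$ to the identity. We use four known facts.

(F1) The $q$ components of heterodyne outcomes are distributed as the homodyne outcomes of the same quadratures plus independent standard normal noise. The same holds for the $p$ components.

(F2) A one-mode Gaussian state with mean $m$ and covariance $\Sigma>I_2$ is the mixture of coherent states with weights $\mathcal N(m,\Sigma-I_2)$. For background on (F1) and (F2), see Weedbrook et al. (2012).

(F3) Consider a subnormalized state of a finite classical variable and a quantum system with separable Hilbert space. Let $P_g$ be the largest probability of guessing the variable by measuring that system. After two-universal hashing to $\ell$ bits with a public seed, the state is within $\sqrt{2^\ell P_g}$ in trace norm of the state in which the hash is replaced by an independent uniform string (Tomamichel et al., 2011; Berta et al., 2016, for infinite dimension).

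(F4) If $G_k$ are independent standard normal variables and $\alpha_k\ge0$, then $\sum_k\alpha_k(G_k^2-1)$ exceeds $2(\kappa\sum_k\alpha_k^2)^{1/2}+2\kappa\max_k\alpha_k$ with probability at most $e^{-\kappa}$ (Laurent and Massart, 2000, Lemma 1).

We record one consequence of (F2). Let $\hat n=[(q-m)^2/\alpha+\alpha p^2-2]/4$, and let $\omega>0$ satisfy $\tau=\tanh(\omega/2)<\alpha\le1$. The state $(1-e^{-\omega})e^{-\omega\hat n}$ has mean $(m,0)$ and covariance $\tau^{-1}\operatorname{diag}(\alpha,\alpha^{-1})$. Since $1-e^{-\omega}=2\tau/(1+\tau)$, (F2) gives
$$
e^{-\omega\hat n}=\frac{1+\tau}{\sqrt{(\alpha-\tau)(\alpha^{-1}-\tau)}}\,
\operatorname{Op}\left(\exp\left\{-\frac{\tau(x_1-m)^2}{2(\alpha-\tau)}-\frac{\tau x_2^2}{2(\alpha^{-1}-\tau)}\right\}\right). \tag{A.1}
$$

### A.1 Proofs of the operator inequalities

**Proof of Lemma 2.** Expand both products over subsets $S\subseteq\{1,\ldots,n\}$. The coefficients $\prod_{i\notin S}\mu_i$ are nonnegative and agree on the two sides. By (6) and (7), it suffices to show that
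$$
T\sigma_ST\le d^{-|S|}\sigma_{S,y}, \tag{A.2}
$$
where $\sigma_S=\bigotimes_{i\in S}\sigma$ acts on $A_SB_S$, and $\sigma_{S,y}=\bigotimes_{i\in S}\sigma_{\theta_i,y_i}$ acts on $A_S$ at each $y$. For empty $S$, this is $T^2\le1$.

All operators in (A.2) act pointwise in the coordinates $y_i$ with $i\notin S$. We fix these coordinates and let $y$ range over $\mathbb R^S$. Write $\gamma_S(y)=\prod_{i\in S}\gamma(y_i)$. Under $\gamma_S$, the string $z_S$ is uniform and independent of $w_S$ by Assumption 1. Hence
$$
\int\gamma_S(y)\Lambda(y)\,dy=d^{-|S|}\sum_{w_S}P(w_S)\sum_{z_S}\Lambda^{(w_S,w_{S^c})}_{(z_S,z_{S^c})}\le d^{-|S|}, \tag{A.3}
$$
because the inner sum runs over distinct elements of one POVM.

The operator $\sigma_S^{1/2}$ is Hilbert–Schmidt. There are therefore bounded operators $R_y$ from $A_SB_S$ to $A_S$, defined for almost every $y$, such that $(\sigma_S^{1/2}\phi)(y)=R_y\phi$. The operator $R_yR_y^\dagger$ is Alice's unnormalized conditional state, so $R_yR_y^\dagger=\gamma_S(y)\sigma_{S,y}$.

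Let $\phi$ and $\varphi$ be vectors on $A^nB_SE$. Since $R_y$ and $\Lambda(y)$ act on different systems,
$$
\begin{aligned}
\big|\langle\phi,\sigma_S^{1/2}T\varphi\rangle\big|
&=\left|\int\big\langle\Lambda(y)^{1/2}\phi,\ R_y^\dagger\varphi(y)\big\rangle\,dy\right|\\
&\le\int\gamma_S(y)^{1/2}\,\|\Lambda(y)^{1/2}\phi\|\,\langle\varphi(y),\sigma_{S,y}\varphi(y)\rangle^{1/2}\,dy\\
&\le d^{-|S|/2}\|\phi\|\left(\int\langle\varphi(y),\sigma_{S,y}\varphi(y)\rangle\,dy\right)^{1/2}.
\end{aligned}
$$
The last step uses the Cauchy–Schwarz inequality and (A.3). Taking the supremum over unit vectors $\phi$ and squaring proves (A.2). ∎

**Proof of Lemma 3.** Consider pairs $(\mathsf A,\mathsf B)$ of bounded self-adjoint operators, where $\mathsf A$ is a function of the commuting family $(K_i)$ and $\mathsf B$ is a function of the commuting family $(J_i)$. Let $\mathcal C$ be the set of pairs with $\|e^{\mathsf B}Te^{-\mathsf A}\|\le1$. This set is closed in norm.

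We show that $\mathcal C$ is convex by the spectral-radius argument used for the Löwner–Heinz inequality (Pedersen, 1972). Let $(\mathsf A,\mathsf B)$ be the midpoint of $(\mathsf A_0,\mathsf B_0),(\mathsf A_1,\mathsf B_1)\in\mathcal C$. Then $\|e^{\mathsf B}Te^{-\mathsf A}\|^2$ is the spectral radius of $e^{-\mathsf A}Te^{\mathsf B_0+\mathsf B_1}Te^{-\mathsf A}$. Conjugation by $e^{(\mathsf A_1-\mathsf A_0)/2}$ turns this operator into
$$
\big(e^{\mathsf B_0}Te^{-\mathsf A_0}\big)^\dagger\big(e^{\mathsf B_1}Te^{-\mathsf A_1}\big),
$$
which has norm at most one. The midpoint thus lies in $\mathcal C$, and convexity follows from closedness.

For $L\ge0$, define
$$
h_L(k)=-\log\big(e^{-k}+e^{-L}\big)=\min(k,L)-\log\big(1+e^{-|k-L|}\big).
$$
The operators $h_L(K_i)$ and $h_L(J_i)$ are bounded because $K_i$ and $J_i$ are bounded below. They are also 1-Lipschitz in $L$ in operator norm. Lemma 2 with $\mu_i=e^{-L_i}$ states that
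$$
\Big(\tfrac12\sum_ih_{L_i}(K_i),\ \tfrac12\sum_ih_{L_i}(J_i)\Big)\in\mathcal C .
$$
Let the $L_i$ be independent exponential variables with rate $t$. This random pair is Bochner integrable, so its mean lies in the closed convex set $\mathcal C$. With $h(k)=\mathbb E\,h_L(k)$, we obtain
$$
\Big\|e^{\frac12\sum_ih(J_i)}\,T\,e^{-\frac12\sum_ih(K_i)}\Big\|\le1 . \tag{A.4}
$$

For $k\ge0$ we have $\mathbb E\min(k,L)=\psi(k)$, and for $k<0$ we have $\mathbb E\min(k,L)=k\ge\psi(k)$. The density of $L$ is at most $t$, so
$$
0\le\mathbb E\log\big(1+e^{-|k-L|}\big)\le t\int_{\mathbb R}\log\big(1+e^{-|x|}\big)\,dx=\frac{\pi^2t}{6}.
$$
Consequently $h\le\psi$ on $[0,\infty)$, and $\psi\le h+\pi^2t/6$ on $\mathbb R$. Multiply the operator in (A.4) on the left by $e^{\frac12\sum_i(\psi-h)(J_i)}$ and on the right by $e^{\frac12\sum_i(h-\psi)(K_i)}$. These factors have norms at most $e^{\pi^2nt/12}$ and $1$, respectively, which proves the claim. ∎

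**Proof of Lemma 4.** (i) On $\mathbb R^2$, define
$$
f_0(x)=e^{-x'\Gamma_0^{-1}x/2},\qquad f(x)=\sqrt{\frac{\det\Gamma_0}{\det\Gamma}}\;e^{-x'\Gamma^{-1}x/2}.
$$
These functions are the same multiple of the densities of $\mathcal N(0,\Gamma_0)$ and $\mathcal N(0,\Gamma)$. Since $\Gamma+\zeta\zeta'=\Gamma_0+I_2$, the convolution of $f$ with $\mathcal N(0,\zeta\zeta')$ equals the convolution of $f_0$ with $\mathcal N(0,I_2)$. Call this function $f_1$. It is even in each argument because $\Gamma_0$ is diagonal.

By (F1), in basis $q$ the vector $D$ is distributed as the outcome of measuring $(q_1,q_2)$ plus independent $\mathcal N(0,\zeta\zeta')$ noise. In basis $p$ the same holds with $(-p_1,p_2)$. Therefore
$$
\mathsf M_q[f(D)]=f_1(q_1,q_2),\qquad \mathsf M_p[f(D)]=f_1(p_1,p_2).
$$
Now let $\operatorname{Op}$ refer to the coherent states of the two normal modes, and let $x_q,x_p\in\mathbb R^2$ collect their $q$ and $p$ coordinates. By (F1) again, the two operators above equal $\operatorname{Op}(f_0(x_q))$ and $\operatorname{Op}(f_0(x_p))$. Since $0\le f_0\le1$,
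$$
f_0(x_q)+f_0(x_p)\le1+f_0(x_q)f_0(x_p).
$$
Apply (A.1) to each normal mode with $\alpha=1$, $m=0$, and $\omega=t\omega_k$. Using $(1-\tau_k)/(1+\tau_k)=e^{-t\omega_k}$, we find $\operatorname{Op}(f_0(x_q)f_0(x_p))=\lambda e^{-tK}$. Finally, (2) gives $e^{-su}=2f(D)/(1+\lambda)$. Hence
$$
\tfrac12\mathsf M_q[e^{-su}]+\tfrac12\mathsf M_p[e^{-su}]\le\frac{1+\lambda e^{-tK}}{1+\lambda}=1-s\psi(K)\le e^{-s\psi(K)}.
$$

(ii) At each $y$, apply (A.1) to $(q_\parallel,q_\perp)$ with $\alpha=\rho$, $m=cy/b$, and $\omega=t\omega_3$. Comparison with (3) gives $\mathsf M_\theta[e^{-tj}]=e^{-tJ_\theta}$. Assumption 2 ensures that $2-e^{-tj}>0$, so $v$ is well defined, and
$$
\mathsf M_\theta[e^{tv}]=2-e^{-tJ_\theta}=1+t\psi(J_\theta)\le e^{t\psi(J_\theta)}. \qquad ∎
$$

### A.2 Proof of the security theorem

**Proof of Theorem 1.** We smooth the attack with two spectral projections. Leverrier (2026) applies spectral filters to the Gaussian components of a de Finetti expansion, whereas here they act on the attack itself. Define
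$$
\Pi=\mathbf 1\Big\{\mathbf K\le U_++\tfrac2s\log\tfrac1\varepsilon\Big\},\qquad
\Pi_\theta=\mathbf 1\Big\{\mathbf J_\theta\ge V_--\tfrac2t\log\tfrac1\varepsilon\Big\}.
$$

For a family $\varphi=(\varphi^\theta)_{\theta\in\{q,p\}^n}$ of vectors on $A^nB^nE$, let $\varphi^\theta(x,y)$ be Eve's unnormalized vector when $\varphi^\theta$ is measured with bases $\theta$ and the data are $(x,y)$. Thus $\int\|\varphi^\theta(x,y)\|^2dx\,dy=\|\varphi^\theta\|^2$. The family defines a classical–quantum state with density $2^{-n}|\varphi^\theta(x,y)\rangle\langle\varphi^\theta(x,y)|$. The *real* state has $\varphi^\theta=\Phi$, and the *auxiliary* state has $\varphi^\theta=\Pi_\theta\Pi\Phi$.

*Step 1: The two states are close on the test event.* Let $\mathcal G$ be the event that the actual data satisfy (1), and define the seminorm
$$
\|\varphi\|_{\mathcal G}^2=2^{-n}\sum_\theta\int\mathbf 1_{\mathcal G}\,\|\varphi^\theta(x,y)\|^2\,dx\,dy .
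$$
The difference between the real and auxiliary families is $\varphi_1+\varphi_2$, where $\varphi_1=(1-\Pi)\Phi$ and $\varphi_2^\theta=(1-\Pi_\theta)\Pi\Phi$.

The vector $\varphi_1$ does not depend on $\theta$, and $\mathbf 1_{\mathcal G}\le e^{sU_+}e^{-sU}$. Tensor products preserve inequalities between positive operators, so Lemma 4(i) gives
$$
\|\varphi_1\|_{\mathcal G}^2
\le e^{sU_+}\Big\langle\varphi_1,\big(\tfrac12\mathsf M_q[e^{-su}]+\tfrac12\mathsf M_p[e^{-su}]\big)^{\otimes n}\varphi_1\Big\rangle
\le e^{sU_+}\langle\varphi_1,e^{-s\mathbf K}\varphi_1\rangle\le\varepsilon^2\|(1-\Pi)\Phi\|^2 .
$$
Similarly, $\mathbf 1_{\mathcal G}\le e^{-tV_-}e^{tV}$, and Lemma 4(ii) applied for each $\theta$ gives
$$
\|\varphi_2\|_{\mathcal G}^2\le e^{-tV_-}\,2^{-n}\sum_\theta\langle\varphi_2^\theta,e^{t\mathbf J_\theta}\varphi_2^\theta\rangle\le\varepsilon^2\|\Pi\Phi\|^2 .
$$
Hence $\|\varphi_1+\varphi_2\|_{\mathcal G}\le\sqrt2\,\varepsilon$. For any two vectors,
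$$
\big\||\phi\rangle\langle\phi|-|\tilde\phi\rangle\langle\tilde\phi|\big\|_1\le\|\phi-\tilde\phi\|\,(\|\phi\|+\|\tilde\phi\|).
$$
Integrating this bound and applying the Cauchy–Schwarz inequality shows that the two states, restricted to $\mathcal G$, differ by at most $2\sqrt2\,\varepsilon$ in trace norm.

*Step 2: The auxiliary raw key is hard to guess.* Fix $\theta$ and a guessing strategy. The operators $T$ and $\Pi_\theta$ commute, since both act pointwise in $y$, one on $E$ and the other on $A^n$. By Lemma 3 and (4),
$$
\|T\Pi_\theta\Pi\Phi\|^2\le\big\|\Pi_\theta e^{-\mathbf J_\theta/2}\big\|^2\,\big\|e^{\mathbf J_\theta/2}Te^{-\mathbf K/2}\big\|^2\,\big\|e^{\mathbf K/2}\Pi\big\|^2\le e^{-H}.
$$
Averaging over $\theta$ shows that, in the auxiliary state, the probability of guessing $Z^n$ from $(\Theta^n,W^n,E)$ is at most $e^{-H}$.

*Step 3: Postprocessing.* Let $\mathcal O$ be the event that Alice accepts and $\widehat Z^n=Z^n$. On $\mathcal O$, the true $Y^n$ is among the values that she checks, so $\mathcal O\subseteq\mathcal G$. Apply the postprocessing to the real and auxiliary states and restrict to $\mathcal O$. The outputs $\varrho_{\mathcal O}$ and $\tilde\varrho_{\mathcal O}$ differ by at most $2\sqrt2\,\varepsilon$ in trace norm by Step 1, and so do their ideal versions.

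Restricting to an event, without renormalizing, cannot increase a guessing probability. The messages in steps 1 and 2 of the protocol, other than $W^n$, increase it by a factor of at most $2^{\ell_{\rm syn}+\ell_{\rm tag}}$. Indeed, a guesser without them can draw the independent hash seed and guess the remaining bits uniformly. The two final keys coincide on $\mathcal O$, so (F3), Step 2, and (5) give
$$
\|\tilde\varrho_{\mathcal O}-\tilde\varrho_{\mathcal O}^{\rm id}\|_1\le\big(2^{\ell+\ell_{\rm syn}+\ell_{\rm tag}}e^{-H}\big)^{1/2}\le\varepsilon .
$$
In the real state, acceptance with $\widehat Z^n\ne Z^n$ has probability at most $2^{-\ell_{\rm tag}}$. The triangle inequality now yields
$$
\tfrac12\|\varrho-\varrho^{\rm id}\|_1\le2\sqrt2\,\varepsilon+\tfrac12\varepsilon+2^{-\ell_{\rm tag}}\le4\varepsilon+2^{-\ell_{\rm tag}}. \qquad ∎
$$

### A.3 Proofs of the key-rate results

**Proof of Lemma 5.** On the reference channel, $D\sim\mathcal N(0,\operatorname{diag}(\nu_1,\nu_2)+\zeta\zeta')$. The variables $X_\parallel-cY/b$ and $X_\perp$ are independent centered normal variables with variances $\rho\nu_3+1$ and $a+1$. Each of $u-u_*$ and $j-j_*$ is therefore a nonnegative combination of two independent squared standard normal variables, with weights summing to $m_u$ and $m_j$, respectively. By (F4), $P(U>U_+-1)\le e^{-\kappa}$. We also have $\operatorname{Var}(j)\le2m_j^2$ and $\mathbb E(j-j_*)^2\le3m_j^2$.

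Write $v=F(tj)/t$ with $F(x)=\log(2-e^{-x})$. Then $F(0)=0$ and $F'(0)=1$. For $x\ge-1/10$,
$$
0<F'(x)=\frac1{2e^x-1}\le\frac54,\qquad F''(x)=-\frac{2e^x}{(2e^x-1)^2}\ge-3 .
$$
It follows that $v\ge j-\frac32tj^2$, and thus $\mathbb Ev\ge\bar\jmath-\frac32t(\bar\jmath^{\,2}+2m_j^2)$.

The variable $R=v-F(tj_*)/t$ satisfies $0\le R\le\frac54(j-j_*)$, so $\mathbb ER^2\le5m_j^2$. Since $e^{-x}\le1-x+x^2/2$ for $x\ge0$, every $\alpha>0$ satisfies
$$
\mathbb Ee^{-\alpha(R-\mathbb ER)}\le e^{5\alpha^2m_j^2/2}.
$$
The Chernoff bound gives $P(V<n\mathbb Ev-m_j\sqrt{10n\kappa})\le e^{-\kappa}$. A union bound completes the proof. ∎

**Proof of Corollary 6.** All implied constants depend only on $(a,\eta,\xi,d)$. As $t\to0$, we have $\tau_k=t\omega_k/2+O(t^3)$, $s=t/2+O(t^2)$, and $\Gamma^{-1}=\operatorname{diag}(\tau_1,\tau_2)+O(t^2)$. In addition,
$$
\frac{\det\Gamma}{\det\Gamma_0}=\frac{1-\zeta_1^2\tau_1-\zeta_2^2\tau_2}{(1-\tau_1)(1-\tau_2)}.
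$$
Substitution gives
$$
\begin{aligned}
m_u&=\tfrac12\sum_{k=1}^2\omega_k(\nu_k+\zeta_k^2)+O(t),& u_*&=-\tfrac12\sum_{k=1}^2\omega_k(1+\zeta_k^2)+O(t),\\
m_j&=\tfrac14\omega_3(2\nu_3+\rho+\rho^{-1})+O(t),& j_*&=j_0-\tfrac14\omega_3(2+\rho+\rho^{-1})+O(t).
\end{aligned}
$$
In particular, Assumption 2 holds for $t\le t_0$ when $t_0$ is small, and
$$
\bar\jmath-\bar u=j_0+\omega_3N_3-\omega_1N_1-\omega_2N_2+O(t)=\log d-\chi_G+O(t).
$$
Since $nt=\kappa/t=\sqrt{n\kappa}$ and $1\le\kappa\le t_0\sqrt{n\kappa}$, equations (4) and (8) yield
$$
H\ge n(\log d-\chi_G)-O(\sqrt{n\kappa}).
$$
For large $C$, the stated key length therefore satisfies (5), and Theorem 1 gives $5\varepsilon$-security.

It remains to bound the abort probability on the reference channel. With probability at least $1-\varepsilon$, all $3n$ coordinates of the data have modulus at most some $M=O(\sqrt{\log(n/\varepsilon)})$. On $[-M-1,M+1]$, the density $\gamma$ is at least $(\varepsilon/n)^{C_1}$ for a constant $C_1$. Each cell of the key map has probability $1/(dQ)$. A cell that meets $[-M,M]$ thus has length at most $(n/\varepsilon)^{C_1}/Q$, provided this number is below one.

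On these cells, the derivatives of $u$ and $v$ with respect to $Y$ are $O(M+1)$, uniformly in $t\le t_0$. For large $C$, the sums $U$ and $V$ consequently vary by at most one over all $Y^n$ compatible with $(Z^n,W^n)$. By Lemma 5, Alice accepts whenever $\widehat Z^n=Z^n$, outside an event of probability at most $3\varepsilon$. ∎
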